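\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathop{\mathbb{E}}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\dom{\mathrm{dom}}
\newcommand\Ent{\mathrm{Ent}}

\begin{document}
\title{Structure and removal on the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hypercontractivity on the symmetric group counts the solutions of $\pi_1\pi_2\pi_3=g$ in sparse sets of permutations, provided that these sets are \emph{global}. When Filmus, Kindler, Lifshitz and Minzer introduced this tool, they left open whether questions about arbitrary product-free sets can be reduced to the global case.

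We give such a reduction, with polynomial losses. For $\eps\ge\exp(-n^{1/300})$, every $F\subseteq S_n$ is contained, up to measure $\eps$, in a set $F^*$ that is built from $\mathrm{poly}(1/\eps)$ cosets of point stabilizers and the sign. These approximations create no false products: every element of $F_1^*F_2^*F_3^*$ has $\eps^{O(1)}(n!)^2$ representations in $F_1F_2F_3$. The same holds for longer products.

As consequences, we obtain:
\begin{enumerate}
  \item A removal lemma for $S_n$ whose bound is polynomial in this range of $\eps$, and quasi-polynomial for all $n$ and $\eps$. The bound available before was exponential, and a polynomial bound for all $\eps$ is false.
  \item A structure theorem: every set with few products is essentially contained in a product-free set of polynomial complexity.
  \item A supersaturation theorem for products in $A_n$, and the asymptotics of the logarithm of the number of product-free subsets of $A_n$.
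\end{enumerate}
\end{abstract}

\section{Introduction}
A subset of a group is \emph{product-free} if it contains no solution of $xy=z$. In the alternating group $A_n$ the largest such sets are by now well understood. Gowers~\cite{Gowers} bounded their density by $O(n^{-1/3})$, and Eberhard~\cite{Eberhard} improved this to $n^{-1/2}\log^{O(1)}n$. Keevash, Lifshitz and Minzer~\cite{KLM} then showed that for large $n$ the maximum is attained by sets of the form
\begin{equation}\label{eq:kedlaya}
\{\pi\in A_n : \pi(x)\in I,\ \pi(I)\cap I=\emptyset\},
\end{equation}
which go back to Kedlaya~\cite{Kedlaya}. The set~\eqref{eq:kedlaya} is product-free for a simple reason, which can be checked by following one point at a time. In this paper we ask whether \emph{every} product-free set of permutations, including ones far sparser than the extremal examples, has a simple description of this kind. We also ask the same about sets that merely contain few products.

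\subsection{Global sets and arbitrary sets}
A set of permutations is \emph{global} if prescribing the images of a few points cannot raise its density by much. Filmus, Kindler, Lifshitz and Minzer~\cite{FKLM} proved the first hypercontractive inequality for global functions on $S_n$, and deduced that global product-free subsets of $A_n$ have density at most $(\log n)^{O(1)}/n$. Keevash and Lifshitz~\cite{KL} proved a sharp form of the inequality. They showed that global subsets of $A_n$ of density at least $\exp(-cn^{1/3})$ contain the expected number of products.

One motivation given in~\cite{FKLM} for studying global sets was the junta method (see~\cite{DF,EL}). One would like to approximate an arbitrary set by a structured one, in a way that preserves product-freeness, and so reduce the general problem to the global one. How to do this was left open there. The later works~\cite{KLM,KL} describe the product-free sets of nearly maximal size. For sparser product-free sets they find a coset of a point stabilizer on which the density increases. Such an increment locates one piece of the set. It does not describe the whole set, nor explain why it has no products.

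\subsection{Removal lemmas in groups}
A closely related question concerns the removal lemma, proved by Green~\cite{Green} for abelian groups and by Kr\'al', Serra and Vena~\cite{KSV} for all finite groups. It says that for each $\eps>0$ there is $\delta>0$ such that if $F_1,F_2,F_3\subseteq G$ have fewer than $\delta|G|^2$ solutions of $xyz=1$, then all solutions can be destroyed by deleting $\eps|G|$ elements from each set. For general groups the bound on $1/\delta$ is of tower type~\cite{Fox}. For $\mathbb{F}_p^n$, Fox and Lov\'asz~\cite{FL} obtained a polynomial bound from the solution of the cap set problem, and this was extended to longer equations in~\cite{FLS}.

For $S_n$, Gowers' mixing theorem gives a polynomial bound as long as $\eps\ge Cn^{-1/3}$. In that range, however, the only product-free obstruction is the sign. For $\eps$ of order $n^{-1/2}$ or less, where sets such as~\eqref{eq:kedlaya} appear, the tower-type bound is vacuous, and we are not aware of any bound substantially better than the trivial one. The resulting bound, uniformly in $n$, is $\delta=\exp(-O(\eps^{-3}\log(1/\eps)))$.

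\subsection{Main results}
We write $\mu$ for the uniform measure on $S_n$, and identify a permutation with its graph, a subset of $[n]\times[n]$. A \emph{restriction} is a set $T\subseteq[n]\times[n]$ that is contained in some permutation, and $S_n^T$ is the set of permutations containing $T$. A \emph{basic set} is a non-empty set consisting of all permutations of one given sign in some $S_n^T$.

\begin{defn}\label{def:complexity}
A subset of $S_n$ has \emph{complexity at most $N$} if it is an intersection of at most $N$ sets, each of which is a union of basic sets of measure at least $1/N$.
\end{defn}

For example, the set~\eqref{eq:kedlaya} has complexity at most $2n$. A set of complexity at most $N$ can be described by $O(N^3)$ bits (Fact~\ref{fact:count}), whereas a general subset of $S_n$ needs $n!$ bits.

\begin{thm}\label{thm:main}
For every $r\ge3$ there is $C>0$ such that the following holds. Let $n\ge 2$ and $\exp(-n^{1/(100r)})\le\eps\le1/2$. Then one can assign to each $F\subseteq S_n$ a set $F^*\subseteq S_n$ so that:
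\begin{enumerate}
  \item $\mu(F\setminus F^*)\le\eps$.
  \item $F^*$ has complexity at most $\eps^{-C}$.
  \item For all $F_1,\dots,F_r\subseteq S_n$ and all $g\in F_1^*F_2^*\cdots F_r^*$, the equation $a_1a_2\cdots a_r=g$ has at least $\eps^{C}(n!)^{r-1}$ solutions with $a_i\in F_i$.
\end{enumerate}
\end{thm}

There is no assumption on the sets $F_i$. Note also that $F^*$ depends only on $F$ (and on $r,\eps$), and that the third item has no exceptional elements $g$: a single solution in the approximations forces a polynomial density of solutions in the original sets.

\begin{remark}
For large $n$ the proof gives $C=100r^2$. We have not optimized the exponent $1/(100r)$, and we do not determine the true range of the theorem. Proposition~\ref{prop:lower} below shows that for $r=3$ it cannot extend to $\eps=e^{-C'n}$ when $C'$ is a large constant.
\end{remark}

\subsection{Applications}
\subsubsection{A quasi-polynomial removal lemma}
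\begin{thm}\label{thm:removal}
For every $r\ge3$ there is $C>0$ such that the following holds for all $n\ge2$ and $0<\eps\le1/2$. Let
\[
\delta=\begin{cases}\eps^{C}&\text{if }\eps\ge\exp(-n^{1/(100r)}),\\ \exp(-C\log^{C}(1/\eps))&\text{otherwise.}\end{cases}
\]
If $a_1\cdots a_r=1$ has fewer than $\delta\,(n!)^{r-1}$ solutions in $F_1\times\dots\times F_r\subseteq S_n^r$, then all of them can be destroyed by deleting at most $\eps\, n!$ elements from each $F_i$.
\end{thm}

Unlike in $\mathbb{F}_p^n$, some loss for very small $\eps$ is unavoidable. This follows from a construction of Cohn and Umans~\cite{CU}.

\begin{prop}\label{prop:lower}
There is $C>0$ such that for infinitely many $n$ there are $F_1,F_2,F_3\subseteq S_n$ with at most $n^{-n/2}e^{Cn}(n!)^2$ solutions of $a_1a_2a_3=1$, which cannot all be destroyed by deleting $e^{-Cn}n!$ elements from each set.
\end{prop}

Thus for $r=3$ the optimal value of $\log(1/\delta)$, uniformly in $n$, is at least of order $\log(1/\eps)\log\log(1/\eps)$ and at most $\log^{O(1)}(1/\eps)$.

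\subsubsection{The structure of product-free sets}
The next theorem is a junta-type approximation of the kind hoped for in~\cite{FKLM}. Sets of low complexity take the place of juntas, as is natural in view of~\eqref{eq:kedlaya}.

\begin{thm}\label{thm:structure}
There is $C>0$ such that the following holds for $n\ge2$ and $\exp(-n^{1/300})\le\eps\le1/2$. Suppose that $F\subseteq S_n$ is product-free, or more generally that it contains fewer than $\eps^C(n!)^2$ solutions of $xy=z$. Then there is a product-free set $J\subseteq S_n$ of complexity at most $\eps^{-C}$ with $\mu(F\setminus J)\le2\eps$.
\end{thm}

\subsubsection{Supersaturation and counting}
Let $\alpha_n$ be the largest size of a product-free subset of $A_n$, which was determined for large $n$ in~\cite{KLM}. The second item below is an analogue for $A_n$ of the count of sum-free sets in abelian groups due to Green and Ruzsa~\cite{GR}.

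\begin{cor}\label{cor:count}
There is $C>0$ such that the following hold for all large $n$.
\begin{enumerate}
  \item If $\exp(-n^{1/300})\le\eps\le 1/2$, then every $F\subseteq A_n$ with $|F|>\alpha_n+2\eps\, n!$ contains at least $\eps^C(n!)^2$ solutions of $xy=z$.
  \item The number of product-free subsets of $A_n$ is $2^{(1+\eta_n)\alpha_n}$, where $0\le\eta_n\le\exp(-n^{1/300}/2)$.
\end{enumerate}
\end{cor}

\subsection{Our techniques}
\subsubsection*{Restricting along a solution}
Suppose that $\pi_1\cdots\pi_r=g$. Each point $x$ traces a path under $\pi_r,\pi_{r-1},\dots,\pi_1$, which uses one pair from each $\pi_i$. If we fix the paths of all points in a set $X$, what remains is the same equation in $S_{n-|X|}$. We look for a small $X$ such that each of the $r$ restricted sets contains a dense global subset. The level-$d$ inequality of~\cite{KL} then produces many solutions.

For a single set this is standard: as long as some restriction raises the density by a factor $L$ per pair, pass to it. The resulting partition is the density-restoring partition of communication complexity~\cite{GPW}, or the spread approximation of Kupavskii and Zakharov~\cite{KZ}.

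\subsubsection*{The cascade}
The difficulty is that a pair \emph{chosen} for the sake of one set is \emph{imposed} on the other $r-1$. This may destroy their globalness, so that they choose further pairs, and so on. Since every solution in $F_1^*\times\dots\times F_r^*$ must be handled, the imposed pairs are not random: they may be any few pairs of $\pi_i$. A union bound over them costs a factor $n$ in density for each imposed pair. A chosen pair gains only a factor $L$, and $L$ has to be a small power of $n$ for the counting step to work. With this accounting the cascade does not die out.

\subsubsection*{Few restrictions are harmful}
Our main lemma shows that most imposed pairs need not be paid for. For a global set of density at least $e^{-K}$, every small restriction that ruins its globalness contains a member of a sparse family of \emph{cores}. A union bound over cores costs only $K^{6}$ per pair, and this cost \emph{does not depend on $L$}. Taking $L=K^{12r}$ then makes the cascade die out.

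By linear programming duality, the lemma amounts to showing that a sufficiently spread random restriction is harmless. We prove this by hiding the restriction inside a much larger uniformly random one, and then using an entropy inequality for permutations. The duality between spread distributions and covers is familiar from the work on sunflowers and thresholds~\cite{ALWZ,FKNP}, and the planting argument follows Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. The way we record cores in a tree is inspired by the fingerprints of the container method~\cite{BMS,ST}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the two published inequalities that we use. In Section~\ref{sec:main} we state three lemmas and derive Theorem~\ref{thm:main} from them. The lemma on cores is proved in Section~\ref{sec:cores}, and the counting lemma in Section~\ref{sec:counting}. Section~\ref{sec:app} contains the applications.

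\section{Preliminaries}\label{sec:prelim}
Products of permutations are compositions, logarithms are natural, and norms are expectation norms. We write $(m)_j=m(m-1)\cdots(m-j+1)$, and $\dom(T)$ for the set of first coordinates of a restriction $T$.

\subsection{Restrictions and globalness}
For $F\subseteq S_n$ let $\mu_T(F)=|F\cap S_n^T|/|S_n^T|$. After relabelling, $S_n^T$ is a copy of $S_{n-|T|}$. Its restrictions are the sets $R$, disjoint from $T$, for which $T\cup R$ is a restriction. We will use statements about $S_m$ inside such copies without further comment.

\begin{defn}
A non-empty set $P\subseteq S_m$ is \emph{$L$-global} if $\mu_R(P)\le L^{|R|}\mu(P)$ for every restriction $R$.
\end{defn}
In the terminology of~\cite{KL}, such a set is $\sqrt L$-global.

For a partition $\lambda$ of $m$, let $\rho_\lambda$ be the corresponding irreducible unitary representation and $d_\lambda$ its dimension. For $f\colon S_m\to\mathbb{R}$ put $\widehat f(\lambda)=\E_\pi f(\pi)\rho_\lambda(\pi)$. The projection $f^{=\lambda}$ of $f$ to the $\lambda$-isotypic component satisfies $\|f^{=\lambda}\|_2^2=d_\lambda\|\widehat f(\lambda)\|_{\mathrm{HS}}^2$. The degree $d$ part $f^{=d}$ is the sum of $f^{=\lambda}$ over all $\lambda$ with $\lambda_1=m-d$.

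\begin{thm}[{Keevash and Lifshitz~\cite[Theorem 1.8]{KL}}]\label{thm:KL}
There is an absolute constant $C_0$ such that the following holds. Let $P\subseteq S_m$ be $L$-global with $\mu(P)=\alpha$, and let $f=1_P/\alpha$. If $1\le d\le\min(\frac18\log(1/\alpha),10^{-5}m)$, then
\[
\|f^{=d}\|_2^2\le\bigl(C_0L^2d^{-1}\log(1/\alpha)\bigr)^d .
\]
\end{thm}

\subsection{Entropy on the symmetric group}
\begin{thm}[Carlen, Lieb and Loss~\cite{CLL}]\label{thm:CLL}
For all $\psi_1,\dots,\psi_m\colon[m]\to\mathbb{R}_{\ge0}$ we have $\E_{\pi\in S_m}\prod_i\psi_i(\pi(i))\le\prod_i\norm{\psi_i}_2$.
\end{thm}

For a probability density $h$ with respect to a uniform measure, let $\Ent(h)=\E[h\log h]$. Suppose $\pi\in S_m$ has density $h$, and let $h_i$ be the density of $\pi(i)$. By Jensen's inequality and Theorem~\ref{thm:CLL}, the expectation of $\log\bigl(\prod_i\sqrt{h_i(\pi(i))}/h(\pi)\bigr)$ is at most $0$. This gives the well-known entropy form
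\begin{equation}\label{eq:CLL}
\sum_{i=1}^m\Ent(h_i)\le2\,\Ent(h).
\end{equation}

\subsection{Parameters}\label{sec:param}
In Sections~\ref{sec:main}--\ref{sec:counting} we fix $r\ge3$, assume that $n$ is sufficiently large in terms of $r$, and put
\[
K=\lfloor n^{1/(80r)}\rfloor,\qquad L=K^{12r}.
\]
In particular $K$ exceeds any given absolute constant, and $K^{80r}\le n\le K^{84r}$. The letter $m$ always denotes an integer with $n/2\le m\le n$.

\section{The structure theorem}\label{sec:main}
\subsection{Three lemmas}
The first lemma is the usual greedy partition into global pieces. We will need its third item in order to share an error budget among the pieces.

\begin{lem}\label{lem:partition}
Let $B\subseteq S_m$ and $\vartheta\ge e^{-K}$. There is a possibly empty list of distinct restrictions $R_1,\dots,R_\ell$ such that the sets $P_j=(B\cap S_m^{R_j})\setminus\bigcup_{i<j}S_m^{R_i}$ satisfy:
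\begin{enumerate}
  \item $P_j$ is $L$-global in $S_m^{R_j}$, and $\mu_{R_j}(P_j)\ge\vartheta L^{|R_j|}$.
  \item $\mu(B\setminus\bigcup_jP_j)\le\vartheta$.
  \item $\sum_j\mu(S_m^{R_j})L^{|R_j|}\le2K$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $B_1=B$. While $\mu(B_j)>\vartheta$, let $R_j$ maximize $\mu_R(B_j)L^{-|R|}$, and put $P_j=B_j\cap S_m^{R_j}$ and $B_{j+1}=B_j\setminus P_j$. Comparing $R_j$ with its extensions shows that $P_j$ is $L$-global. Comparing it with $\emptyset$ gives $\mu_{R_j}(P_j)\ge L^{|R_j|}\mu(B_j)$. This proves the first two items, and also gives
\[
\mu(S_m^{R_j})L^{|R_j|}\le\frac{\mu(P_j)}{\mu(B_j)}=1-\frac{\mu(B_{j+1})}{\mu(B_j)} .
\]
The right-hand side is at most $\log(\mu(B_j)/\mu(B_{j+1}))$ for $j<\ell$, and at most $1$ for $j=\ell$. So if $\ell\ge1$, the sum in the third item is at most $1+\log(1/\vartheta)\le2K$.
\end{proof}

The second lemma is the heart of the paper.

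\begin{defn}
A restriction $T$ is \emph{harmless} for $P\subseteq S_m$ if there is a set $Q\subseteq P\cap S_m^T$ that is $200L$-global in $S_m^T$ and has $\mu_T(Q)\ge\mu(P)/7$.
\end{defn}

\begin{lem}\label{lem:cores}
Let $P\subseteq S_m$ be $L$-global with $\mu(P)\ge e^{-K}$. Then there is a family $\mathcal{C}(P)$ of non-empty restrictions, called \emph{cores}, such that
\[
\sum_{R\in\mathcal{C}(P)}\mu(S_m^R)\,K^{-6|R|}\le\frac1{4K},
\]
and every restriction of size at most $K$ that contains no core is harmless for $P$.
\end{lem}

The third lemma is a variant of the mixing theorem of~\cite{KL}, in which the globalness parameter is a power of $n$.

\begin{lem}\label{lem:counting}
Let $Q_1,\dots,Q_r\subseteq S_m$ be $200L$-global sets of even permutations, each of measure at least $e^{-K}$. Then $a_1\cdots a_r=1$ has at least $(m!)^{r-1}\prod_i\mu(Q_i)$ solutions with $a_i\in Q_i$.
\end{lem}

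Lemmas~\ref{lem:cores} and~\ref{lem:counting} are proved in Sections~\ref{sec:cores} and~\ref{sec:counting}. The rest of this section deduces Theorem~\ref{thm:main}.

\subsection{The tree of a set}
Fix $\eps$ as in Theorem~\ref{thm:main}, and put
\[
\theta=\eps/4,\qquad s=\frac{\log(1/\theta)}{6\log K}.
\]
The number $s$ need not be an integer. Since $\log(1/\theta)\le n^{1/(100r)}+\log4\le K/3$, we have
\begin{equation}\label{eq:params}
K^{6s}=1/\theta,\qquad \theta^2/7\ge e^{-K},\qquad 2s\le K,\qquad n^s\le\theta^{-14r}.
\end{equation}

Let $F\subseteq S_n$ be a set whose elements all have the same sign. We build a rooted tree whose levels alternate between \emph{splitting nodes} and \emph{global nodes}. Each node $v$ carries a restriction $T_v$ and a set $F_v\subseteq F\cap S_n^{T_v}$. The pairs of $T_v$ are divided into $p_v$ \emph{chosen} pairs and $q_v$ \emph{imposed} pairs, where $q_v\le s$. The \emph{threshold} of $v$ is
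\[
\theta_v=\theta L^{p_v}K^{-6q_v}\ \ge\ \theta^2L^{p_v}\ \ge\ e^{-K}.
\]
The root is a splitting node with $T_v=\emptyset$ and $F_v=F$. The children are defined as follows.
\begin{itemize}
  \item Let $v$ be a splitting node. Apply Lemma~\ref{lem:partition} to $F_v$ inside $S_n^{T_v}$ with $\vartheta=\theta_v$. We call the resulting $R_1,\dots,R_\ell$ the \emph{list} of $v$. For each $j$ there is a global child $u$ with $T_u=T_v\cup R_j$ and $F_u=P_j$. The pairs of $R_j$ are chosen.
  \item Let $u$ be a global node. Apply Lemma~\ref{lem:cores} to $F_u$ inside $S_n^{T_u}$. For each $R\in\mathcal{C}(F_u)$ with $q_u+|R|\le s$ there is a splitting child $v$ with $T_v=T_u\cup R$ and $F_v=F_u\cap S_n^{T_v}$. The pairs of $R$ are imposed.
\end{itemize}
By Lemma~\ref{lem:partition}, at a global node $u$ the set $F_u$ is $L$-global in $S_n^{T_u}$, and
\begin{equation}\label{eq:density}
1\ \ge\ \mu_{T_u}(F_u)\ \ge\ \theta_u\ \ge\ \theta^2L^{p_u}.
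\end{equation}
Hence $K^{12rp_u}\le\theta^{-2}=K^{12s}$. So every node $v$ satisfies
\begin{equation}\label{eq:chosen}
p_v\le s/r,\qquad |T_v|\le2s .
\end{equation}
In particular, the lemmas are always applied in a copy of $S_m$ with $m\ge n/2$, and their hypotheses hold. The tree is finite, because cores are non-empty and $q_v\le s$.

Next we let an arbitrary $\pi\in S_n$, not necessarily in $F$, descend the tree. Every $\pi$ \emph{reaches} the root. If $\pi$ reaches a splitting node $v$, then it reaches the child that corresponds to the first restriction in the list of $v$ contained in $\pi$. If there is no such restriction, we say that $\pi$ \emph{fails at $v$}. If $\pi$ reaches a global node, then it reaches every child $v$ with $T_v\subseteq\pi$. By induction, $F_v$ is exactly the set of elements of $F$ that reach $v$.

\begin{claim}\label{claim:fail}
The elements of $F$ that fail at some node form a set of measure at most $2\theta$.
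\end{claim}
\begin{proof}
For a splitting node $v$, let $\phi_v$ be the $\mu_{T_v}$-measure of the set of elements of $F_v$ that fail at $v$ or at a descendant of $v$. We show that $\phi_v\le2\theta_v$, by induction from the leaves.

The elements failing at $v$ itself contribute at most $\theta_v$, by the second item of Lemma~\ref{lem:partition}. The grandchild of $v$ obtained from $R_j$ and a core $R\in\mathcal{C}(P_j)$ has threshold $\theta_vL^{|R_j|}K^{-6|R|}$. Therefore
\[
\phi_v\le\theta_v+2\theta_v\sum_j\mu_{T_v}(S_n^{T_v\cup R_j})L^{|R_j|}\sum_{R\in\mathcal{C}(P_j)}\mu_{T_v\cup R_j}(S_n^{T_v\cup R_j\cup R})K^{-6|R|}
\le\theta_v+2\theta_v\cdot2K\cdot\frac1{4K}=2\theta_v .
\]
The claim is the case of the root.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
If $n$ is bounded in terms of $r$, take $F^*=F$. This set is a union of singletons, which are basic sets. Since $\eps\le1/2$, all three items hold once $C$ is large enough. So we may assume that $n$ is large.

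Given $F\subseteq S_n$, build one tree for its even part and one for its odd part. Let $F^*$ be the set of all $\pi\in S_n$ that fail at no node of the tree belonging to the sign of $\pi$. Claim~\ref{claim:fail} gives $\mu(F\setminus F^*)\le4\theta=\eps$, which is the first item.

\paragraph{The complexity of $F^*$.}
Let $v$ be a splitting node of one of the two trees. Let $D_v$ consist of the permutations that do not fail at $v$, together with all permutations of the sign belonging to the other tree. Then $F^*=\bigcap_vD_v$.

A permutation $\pi$ fails at $v$ if and only if the following three conditions hold:
\begin{itemize}
  \item $T_v\subseteq\pi$;
  \item at each splitting ancestor of $v$, it contains no restriction that is listed before the one leading to $v$;
  \item it contains no restriction from the list of $v$.
\end{itemize}
Listed restrictions have size at most $s$, by~\eqref{eq:chosen}. The condition $(i,j)\notin\pi$ defines a union of sets $S_n^T$ with $|T|=1$, and it is needed only when $T_v\ne\emptyset$, in which case $s\ge1$. Hence $D_v$ is a union of basic sets of measure at least $n^{-s}/2$.

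A splitting node is determined by the sequence of at most $2s$ pairs added on the way to it, provided that we mark each pair as chosen, as imposed and last in its core, or as imposed and not last. So each tree has at most $2(3n^2)^{2s}\le2n^{6s}$ splitting nodes. By~\eqref{eq:params}, the complexity of $F^*$ is at most $4n^{6s}\le\theta^{-85r}\le\eps^{-255r}$, where we used $\eps^3\le\theta\le1/8$.

\paragraph{Running the cascade.}
Let $g=\pi_1\cdots\pi_r$ with $\pi_i\in F_i^*$. For each $i$ we work in the tree of the part of $F_i$ that has the sign of $\pi_i$. Put $\tau_i=\pi_{i+1}\cdots\pi_r$, so that $\tau_r=1$ and $\tau_0=g$. For $x\in[n]$ and $X\subseteq[n]$ define
\[
e_i(x)=(\tau_i(x),\tau_{i-1}(x)),\qquad E_i(X)=\{e_i(x):x\in X\}.
\]
Then $x\mapsto e_i(x)$ is a bijection from $[n]$ to the set of pairs of $\pi_i$.

We maintain, for each $i$, a global node $u_i$ that is reached by $\pi_i$. Given these nodes, let $X$ be the set of all $x$ such that $e_i(x)$ is a chosen pair of $u_i$ for some $i$. By~\eqref{eq:chosen} we always have $|X|\le s$. We also maintain that $T_{u_i}\subseteq E_i(X)$ for all $i$.

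Initially $u_i$ is the child of the root reached by $\pi_i$. It exists because $\pi_i$ does not fail, and all its pairs are chosen. Now suppose that for some $i$ the restriction $E_i(X)\setminus T_{u_i}$ contains a core $R\in\mathcal{C}(F_{u_i})$. Then $q_{u_i}+|R|\le|X|\le s$, so $R$ defines a child $v$ of $u_i$, and $\pi_i$ reaches $v$. As $\pi_i$ does not fail at $v$, it reaches a child of $v$, which becomes the new $u_i$. The new imposed pairs already lie in $E_i(X)$, and the new chosen pairs are accounted for by enlarging $X$. So the invariant is preserved.

Each step increases $\sum_iq_{u_i}$, so the process stops. At that point no $E_i(X)\setminus T_{u_i}$ contains a core. By Lemma~\ref{lem:cores} and~\eqref{eq:density}, there are sets $Q_i\subseteq F_i\cap S_n^{E_i(X)}$ that are $200L$-global in $S_n^{E_i(X)}$ and satisfy
\[
\mu_{E_i(X)}(Q_i)\ge\theta^2/7\ge e^{-K}.
\]
All elements of $Q_i$ have the sign of $\pi_i$.

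\paragraph{Counting the solutions.}
The map $a\mapsto a'=\tau_{i-1}^{-1}a\tau_i$ identifies $S_n^{E_i(X)}$ with the symmetric group on $[n]\setminus X$. It preserves globalness and sends $\pi_i$ to the identity, so it sends $Q_i$ to a set of even permutations. Moreover, $a_1'\cdots a_r'=g^{-1}a_1\cdots a_r$. By Lemma~\ref{lem:counting} and~\eqref{eq:params}, the number of solutions of $a_1\cdots a_r=g$ with $a_i\in Q_i$ is at least
\[
\bigl((n-|X|)!\bigr)^{r-1}(\theta^2/7)^r\ \ge\ n^{-s(r-1)}\theta^{3r}(n!)^{r-1}\ \ge\ \theta^{14r^2}(n!)^{r-1}\ \ge\ \eps^{42r^2}(n!)^{r-1}.
\]
This proves the third item.\qed

\section{Proof of Lemma~\ref{lem:cores}}\label{sec:cores}
\paragraph{Proof overview.}
We show that every sufficiently spread distribution on small restrictions gives positive probability to a harmless restriction $T$. To do so, we split the coordinates at random into a small set $W$ containing $\dom(T)$, a somewhat larger hidden set, and the remaining set $V$. By an entropy argument, the values on $W$ hardly affect the density of $P$, even after the values on $V$ have been revealed. A second moment argument shows that this stays true when $T$ is planted in $W$. Finally, any given small restriction $R$ usually lies over $V$. This lets us compare the density of $P$ under $T\cup R$ with its density under $R$, for all $R$ at once and without a union bound.

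\medskip
Throughout the section, $P\subseteq S_m$ has measure at least $e^{-K}$, and $f=1_P/\mu(P)$. For a restriction $T$, let $\bar f(T)$ be the average of $f$ over $S_m^T$. For $I\subseteq[m]$, let $f_I(\pi)=\bar f(\pi|_I)$ be the conditional expectation of $f$ given the values on $I$.

\subsection{Revealing a few more coordinates}
\begin{claim}\label{claim:entropy}
Let $V,W\subseteq[m]$ be a uniformly random pair of disjoint sets of sizes $v$ and $w$, and suppose that $z=m-v-w\ge1$. Then
\[
\E_{V,W}\norm{f_{V\cup W}-f_V}_1\le2\sqrt{Kw/z}.
\]
\end{claim}
\begin{proof}
Let $h(j)$ be the average of $\Ent(f_I)$ over all sets $I$ of size $j$. Fix such an $I$, let $\pi$ be uniform in $P$, and condition on $\pi|_I$. The conditional law lives on a copy of $S_{m-j}$. The average value of $\Ent$ for its density is $\Ent(f)-\Ent(f_I)\le K$. Applying~\eqref{eq:CLL} to this law and averaging gives
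\[
\sum_{i\notin I}\bigl(\Ent(f_{I\cup\{i\}})-\Ent(f_I)\bigr)\le2K .
\]
Thus $h(j+1)-h(j)\le2K/(m-j)$, and so $h(v+w)-h(v)\le2Kw/z$. The left-hand side is the average over $V,W$ of $\E[f_{V\cup W}\log(f_{V\cup W}/f_V)]$. The claim now follows from the inequalities of Pinsker and Jensen.
\end{proof}
This proof is valid in a symmetric group of any degree. From now on we fix
\[
z=\Bigl\lfloor\frac m{10K}\Bigr\rfloor,\qquad w=\Bigl\lfloor\frac z{10^6K}\Bigr\rfloor,\qquad y=w+z,\qquad M=10^9K^3 .
\]
By the choices in Section~\ref{sec:param},
\begin{equation}\label{eq:wz}
2\sqrt{Kw/z}\le0.002,\qquad w\ge\frac m{10^8K^2}\ge2K,\qquad 5K^2L\le y\le\frac m{5K}.
\end{equation}

\subsection{Planting a spread restriction}
Call a probability distribution $\nu$ on restrictions of size at most $K$ \emph{spread} if $\Pr_{T\sim\nu}[R\subseteq T]\le(Mm)^{-|R|}$ for every restriction $R$. Below, $\Gamma$ is a uniformly random restriction of size $w$, and $\E_{\Gamma\supseteq T}$ denotes expectation conditioned on $T\subseteq\Gamma$.

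\begin{claim}\label{claim:plant}
If $\nu$ is spread and $0\le\phi\le1$, then $\E_{T\sim\nu}\E_{\Gamma\supseteq T}\phi(\Gamma)\le\sqrt{2\E_\Gamma\phi(\Gamma)}$.
\end{claim}
\begin{proof}
A fixed restriction of size $j\le w$ lies in $\Gamma$ with probability $\xi_j=(w)_j/(m)_j^2$. The planted law of $\Gamma$ has density
\[
Z(\Gamma)=\sum_{T\subseteq\Gamma}\nu(T)/\xi_{|T|}
\]
with respect to the uniform law. By Cauchy--Schwarz it suffices to prove that $\E Z^2\le2$.

The ratios $\xi_{j+1}/\xi_j=(w-j)/(m-j)^2$ decrease with $j$, as $2w\le m$. Hence $\xi_{j+j'-i}\le\xi_j\xi_{j'}/\xi_i$ whenever $i\le j,j'\le K$. Also $\xi_i\ge(w/2m^2)^i$ for $i\le K$. For independent $T,T'\sim\nu$ we obtain
\[
\E Z^2\le\E_{T,T'}\Bigl(\frac{2m^2}w\Bigr)^{|T\cap T'|}
\le\E_T\sum_{R\subseteq T}\Bigl(\frac{2m^2}w\Bigr)^{|R|}(Mm)^{-|R|}
\le\Bigl(1+\frac{2m}{wM}\Bigr)^K\le\Bigl(1+\frac1{5K}\Bigr)^K\le2 .\qedhere
\]
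\end{proof}

\subsection{Undoing a restriction by reshuffling}
The next claim is the only step of this section that uses the globalness of $P$.

\begin{claim}\label{claim:reshuffle}
Suppose that $P$ is $L$-global. Let $T,R$ be disjoint restrictions of size at most $K$ whose union is a restriction. Let $Y$ be uniform among the sets of size $y$ that contain $\dom(T)$ and are disjoint from $\dom(R)$. Then
\[
\E_Y\ \E_{\pi\in S_m^{T\cup R}}f_{[m]\setminus Y}(\pi)\le3L^{|R|}.
\]
\end{claim}
\begin{proof}
The left-hand side equals $\E f(\pi')$, where $\pi'$ is obtained from $\pi$ by permuting its values on $Y$ uniformly at random. Note that $\pi'\in S_m^R$. Let $I$ and $J$ be the domain and the image of $T$, and let $\Delta=\pi'\cap(I\times J)$.

The law of $\pi'$ is unchanged if we multiply on the right by a permutation fixing the domain of $T\cup R$ pointwise, or on the left by a permutation fixing its image pointwise. Two elements of $S_m^R$ lie in the same orbit of these operations exactly when they have the same intersection with $I\times J$. So, conditioned on $\Delta=\Delta_0$, the permutation $\pi'$ is uniform among the elements of $S_m^{R\cup\Delta_0}$ that have no further pair in $I\times J$. These form at least a $1-K^2/(m-2K)\ge1/2$ fraction of $S_m^{R\cup\Delta_0}$. Hence
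\[
\E[f(\pi')\mid\Delta=\Delta_0]\le2\bar f(R\cup\Delta_0)\le2L^{|R|+|\Delta_0|}.
\]
There are at most $K^{2j}/j!$ choices of $\Delta_0$ of size $j$. Since $I\subseteq Y$ and $J\subseteq\pi(Y)$, each of them is contained in $\pi'$ with probability $1/(y)_j\le(2/y)^j$. Summing over $\Delta_0$ and using~\eqref{eq:wz}, we get
\[
\E f(\pi')\le2L^{|R|}\exp(2K^2L/y)\le2e^{0.4}L^{|R|}\le3L^{|R|}.\qedhere
\]
\end{proof}

\subsection{Spread restrictions are harmless}
\begin{prop}\label{prop:spread}
If $P$ is $L$-global and $\nu$ is spread, then some $T$ in the support of $\nu$ is harmless for $P$.
\end{prop}
\begin{proof}
Given $\Gamma$, put $W=\dom(\Gamma)$, and let $V$ be a uniformly random subset of $[m]\setminus W$ of size $m-y$. Define
\[
\beta(\Gamma)=\E_V\E_{\pi\in S_m^\Gamma}\Bigl[f(\pi)\,1_{f_{V\cup W}(\pi)>2f_V(\pi)}\Bigr],
\qquad
\phi(\Gamma)=\min\bigl(1,\ |\bar f(\Gamma)-1|+\beta(\Gamma)\bigr).
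\]
The indicator depends only on $\pi|_{V\cup W}$, so we may replace $f$ by $f_{V\cup W}$ in the definition of $\beta$. Where the indicator equals $1$ we have $f_{V\cup W}\le2(f_{V\cup W}-f_V)$. As $f_{V\cup W}$ and $f_V$ have the same mean, Claim~\ref{claim:entropy} gives
\[
\E_\Gamma\beta(\Gamma)\le2\E_{V,W}\E_\pi(f_{V\cup W}-f_V)_+=\E_{V,W}\norm{f_{V\cup W}-f_V}_1\le0.002 .
\]
The same claim with $v=0$ gives $\E_\Gamma|\bar f(\Gamma)-1|\le0.002$. So $\E_\Gamma\phi\le0.004$. By Claim~\ref{claim:plant}, there is $T$ in the support of $\nu$ with
\begin{equation}\label{eq:goodT}
\E_{\Gamma\supseteq T}\phi(\Gamma)\le0.1 .
\end{equation}
We show that this $T$ is harmless.

From now on $W$ is uniform among the sets of size $w$ containing $\dom(T)$, and $V$ is chosen from $W$ as before. Note that if $\pi$ is uniform in $S_m^T$, then $\pi|_W$ has the law of $\Gamma$ conditioned on $T\subseteq\Gamma$. For $\pi\in S_m^T$ let
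\[
\gamma(\pi)=\Pr_{V,W}\bigl[f_{V\cup W}(\pi)\le2f_V(\pi)\bigr],
\qquad\text{and put}\qquad
Q=\{\pi\in P\cap S_m^T:\gamma(\pi)\ge1/2\}.
\]

\paragraph{The density of $Q$.}
We first check that $\bar f(T)<3/2$. Otherwise $P$ has density at least $e^{-K}$ in $S_m^T$. Claim~\ref{claim:entropy}, applied inside $S_m^T$ with $v=0$, then gives $\E_{\Gamma\supseteq T}|\bar f(\Gamma)/\bar f(T)-1|\le0.002$. So with probability at least $0.98$ we have $\bar f(\Gamma)\ge\frac56\bar f(T)\ge\frac54$, and thus $\phi(\Gamma)\ge\frac14$. This contradicts~\eqref{eq:goodT}.

Next, $\bar f(\Gamma)-\beta(\Gamma)$ is non-negative and at least $1-|\bar f(\Gamma)-1|-\beta(\Gamma)$, so it is at least $1-\phi(\Gamma)$. Therefore
\[
\E_{\pi\in S_m^T}[f(\pi)\gamma(\pi)]=\E_{\Gamma\supseteq T}\bigl[\bar f(\Gamma)-\beta(\Gamma)\bigr]\ge0.9 .
\]
The permutations outside $Q$ contribute at most $\bar f(T)/2\le0.75$ to the left-hand side. Hence
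\begin{equation}\label{eq:Qdense}
\mu_T(Q)\ge0.15\,\mu(P)\ge\mu(P)/7 .
\end{equation}

\paragraph{The globalness of $Q$.}
Let $R$ be a non-empty restriction of $S_m^T$. If $|R|>K$, then
\[
\mu_{T\cup R}(Q)\le1\le7e^K\mu_T(Q)\le(200L)^{|R|}\mu_T(Q).
\]
So assume that $|R|\le K$, and let $\mathcal{E}$ be the event that $\dom(R)\subseteq V$. The set $Y=[m]\setminus V$ is uniform among the sets of size $y$ containing $\dom(T)$, so $\mathcal{E}$ fails with probability at most $Ky/m\le1/5$. By the definition of $Q$, every $\pi\in S_m^T$ therefore satisfies
\[
1_Q(\pi)\le4\E_{V,W}\Bigl[1_{\mathcal{E}}\,1_{f_{V\cup W}(\pi)\le2f_V(\pi)}\Bigr].
\]
Multiply by $f(\pi)$ and average over $\pi\in S_m^{T\cup R}$. When $\mathcal{E}$ holds, both the indicator and membership in $S_m^{T\cup R}$ depend only on $\pi|_{V\cup W}$. So we may replace $f$ by $f_{V\cup W}$, and then bound it by $2f_V$. Using Claim~\ref{claim:reshuffle}, we conclude that
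\[
\frac{\mu_{T\cup R}(Q)}{\mu(P)}\le8\,\E_{V}\Bigl[\E_{\pi\in S_m^{T\cup R}}f_V(\pi)\ \Big|\ \mathcal{E}\Bigr]\le24L^{|R|}.
\]
Together with~\eqref{eq:Qdense}, this gives $\mu_{T\cup R}(Q)\le168L^{|R|}\mu_T(Q)\le(200L)^{|R|}\mu_T(Q)$.
\end{proof}

\subsection{Finding the cores}
\begin{proof}[Proof of Lemma~\ref{lem:cores}]
Let $\mathcal{T}$ be the family of restrictions of size at most $K$ that are not harmless for $P$. The empty restriction is harmless, so $\emptyset\notin\mathcal{T}$. Consider the linear program of maximizing $\sum_{T\in\mathcal{T}}\nu(T)$ over $\nu\ge0$, subject to
\[
\sum_{T\in\mathcal{T}:\,T\supseteq R}\nu(T)\le(Mm)^{-|R|}\qquad\text{for all restrictions $R$ with }1\le|R|\le K .
\]
Its value is less than $1$. Indeed, otherwise we could scale down a solution to a spread distribution supported on $\mathcal{T}$, contradicting Proposition~\ref{prop:spread}. By duality there are weights $\omega(R)\ge0$, for $1\le|R|\le K$, such that
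\[
\sum_R\omega(R)(Mm)^{-|R|}\le1,\qquad\text{and}\qquad\sum_{\emptyset\ne R\subseteq T}\omega(R)\ge1\quad\text{for all }T\in\mathcal{T}.
\]
Let $\mathcal{C}(P)=\{R:\omega(R)\ge(2K)^{-|R|}\}$. For $T\in\mathcal{T}$ we have $\sum_{\emptyset\ne R\subseteq T}(2K)^{-|R|}\le e^{1/2}-1<1$, so $T$ contains a member of $\mathcal{C}(P)$.

Finally, $\sum_{R\in\mathcal{C}(P)}(2KMm)^{-|R|}\le1$, and $\mu(S_m^R)\le(2/m)^{|R|}$ for $|R|\le K$. As cores are non-empty,
\[
\sum_{R\in\mathcal{C}(P)}\mu(S_m^R)K^{-6|R|}
\le\sum_{R\in\mathcal{C}(P)}(2KMm)^{-|R|}\Bigl(\frac{4KM}{K^6}\Bigr)^{|R|}
\le\frac{4\cdot10^9}{K^2}\le\frac1{4K}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:counting}}\label{sec:counting}
We follow the Fourier-analytic argument of~\cite{Gowers,FKLM,KL}. It needs a lower bound on dimensions.

\begin{fact}\label{fact:dim}
If $\lambda$ is a partition of $m$ and $j\le\min(\lambda_1,m-\lambda_1)$, then $d_\lambda\ge\binom{\lambda_1}{j}$.
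\end{fact}
\begin{proof}
Take a subdiagram of $\lambda$ consisting of its first row and $j$ further boxes. These boxes lie in the first $j$ columns. Put $1,\dots,j$ at the start of the first row. Put any $j$ of the numbers $j+1,\dots,j+\lambda_1$ in the further boxes, in a fixed standard pattern, and the others in the rest of the first row. Each choice extends to a different standard tableau of shape $\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:counting}]
Let $f_i=1_{Q_i}/\mu(Q_i)$, and let $\Lambda$ be the number of solutions divided by $(m!)^{r-1}\prod_i\mu(Q_i)$. By Fourier inversion,
\[
\Lambda=\sum_\lambda d_\lambda\,\mathrm{tr}\bigl(\widehat{f_1}(\lambda)\cdots\widehat{f_r}(\lambda)\bigr).
\]
The $f_i$ are supported on even permutations, so a partition and its transpose contribute equally. In particular, the trivial and sign representations contribute $1$ each. Bounding each remaining trace by a product of Hilbert--Schmidt norms, and using $1-r/2\le-r/6$, we get
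\begin{equation}\label{eq:fourier}
|\Lambda-2|\le2\sum_\lambda d_\lambda^{-r/6}\prod_{i=1}^r\|f_i^{=\lambda}\|_2 ,
\end{equation}
where the sum is over the partitions $\lambda\ne(m)$ whose first row is at least as long as their first column. By Cauchy--Schwarz, for any family $\mathcal{L}$ of partitions,
\[
\sum_{\lambda\in\mathcal{L}}\prod_i\|f_i^{=\lambda}\|_2\le\prod_i\Bigl(\sum_{\lambda\in\mathcal{L}}\|f_i^{=\lambda}\|_2^2\Bigr)^{1/2}.
\]
We group the terms of~\eqref{eq:fourier} according to $d=m-\lambda_1$.

\paragraph{The degrees $1\le d\le10K$.}
Put $B=K^{24r+2}$. We claim that $\|f_i^{=d}\|_2^2\le B^d$. If $d\le\frac18\log(1/\mu(Q_i))$, this follows from Theorem~\ref{thm:KL}, since $C_0(200L)^2K\le B$. Otherwise $\|f_i^{=d}\|_2^2\le1/\mu(Q_i)\le e^{8d}\le B^d$. By Fact~\ref{fact:dim},
\[
d_\lambda\ge\binom{m-d}{d}\ge\Bigl(\frac m{20K}\Bigr)^d\ge K^{(80r-2)d}\ge(KB)^{3d}.
\]
So degree $d$ contributes at most $(KB)^{-rd/2}B^{rd/2}=K^{-rd/2}$ to the sum in~\eqref{eq:fourier}.

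\paragraph{The degrees $d>10K$.}
Here $\lambda_1\ge\sqrt m\ge20K$, so Fact~\ref{fact:dim} gives $d_\lambda\ge\binom{\lambda_1}{10K}\ge2^{10K}$. Since $\norm{f_i}_2^2\le e^K$, all these terms together contribute at most $2^{-10Kr/6}e^{Kr/2}\le e^{-Kr/2}$.

\medskip
As $K$ is large, the right-hand side of~\eqref{eq:fourier} is at most $1$. Hence $\Lambda\ge1$.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{The removal lemma}
\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Suppose first that $\eps\ge\exp(-n^{1/(100r)})$. The third item of Theorem~\ref{thm:main} shows that $1\notin F_1^*\cdots F_r^*$. So deleting $F_i\setminus F_i^*$ from each $F_i$ destroys all solutions.

Otherwise $n<\log^{100r}(1/\eps)$, and in particular $\log(1/\eps)>1$. Then $(n!)^{r-1}\le\exp(rn^2)\le1/\delta$, provided that $C\ge200r$. So there are no solutions to begin with.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
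Let $n=t(t+1)/2$, and identify $[n]$ with the set of triples of non-negative integers with sum $t-1$. Let $H_i$ be the subgroup that preserves the $i$th coordinate of every triple. Cohn and Umans~\cite{CU} showed that $h_1h_2h_3=1$, with $h_i\in H_i$, implies $h_1=h_2=h_3=1$. The three subgroups have the same order $H=\prod_{j\le t}j!=n^{n/2}e^{O(n)}$.

Take $F_1=H_1H_2$, $F_2=H_2H_3$ and $F_3=H_3H_1$. If $(h_1h_2)(h_2'h_3)(h_3'h_1')=1$, then $(h_1'h_1)(h_2h_2')(h_3h_3')=1$, so $h_i'=h_i^{-1}$ for all $i$. Thus there are exactly $H^3=n^{-n/2}e^{O(n)}(n!)^2$ solutions, and each element of each $F_i$ lies in exactly $H$ of them. Destroying them all requires at least $H^2=e^{-O(n)}n!$ deletions in total.
\end{proof}

\subsection{The structure of product-free sets}
\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Apply Theorem~\ref{thm:main} with $r=3$ to $F$ and to $F^{-1}$, and put
\[
J=F^*\cap\bigl((F^{-1})^*\bigr)^{-1}.
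\]
Then $\mu(F\setminus J)\le2\eps$. Inversion maps basic sets to basic sets, so $J$ has complexity at most $2\eps^{-C}\le\eps^{-C-1}$. If $x,y,z\in J$ satisfied $xy=z$, then $1=xyz^{-1}\in F^*F^*(F^{-1})^*$. The set $F$ would then contain at least $\eps^C(n!)^2$ solutions of $xy=z$. So the theorem holds with the constant $C+1$.
\end{proof}

\subsection{Supersaturation and counting}
\begin{fact}\label{fact:count}
For integers $n,N\ge2$, there are at most $2^{2N^3}$ subsets of $S_n$ of complexity at most $N$.
\end{fact}
\begin{proof}
Every basic set is given by a sign and a restriction of some size $j\le n-2$, and then it has measure $1/(2(n)_j)$. If this is at least $1/N$, the number of basic sets with the given $j$ is at most $2(n)_j^2/j!\le N^2/(2\cdot j!)$. So there are at most $2N^2$ basic sets of measure at least $1/N$, and at most $2^{2N^2}$ unions of them. One such union is $S_n$, so we may assume that exactly $N$ unions are intersected.
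\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
If $F\subseteq A_n$ has fewer than $\eps^C(n!)^2$ solutions, take $J$ from Theorem~\ref{thm:structure}. Then $|F|\le|J\cap A_n|+2\eps\,n!\le\alpha_n+2\eps\,n!$. This proves the first item.

For the second item, the subsets of an extremal set give $\eta_n\ge0$. For the upper bound, let $\eps=\exp(-n^{1/300})$ and $N=\lceil\eps^{-C}\rceil$. A product-free $F\subseteq A_n$ is determined by the set $J$, by the subset $F\cap J$ of $J\cap A_n$, and by $F\setminus J$. By Fact~\ref{fact:count}, the binary logarithm of the number of such $F$ is at most
\[
2N^3+\alpha_n+2\eps\,n!\log_2\frac e{2\eps}.
\]
The set $\{\pi\in A_n:\pi(1)=2\}$ is product-free, so $\alpha_n\ge(n-1)!/2$. Hence the displayed quantity is at most $(1+\sqrt\eps)\,\alpha_n$ for large $n$.
\end{proof}

\subsection{How far does the polynomial bound extend?}
For $r=3$, the polynomial removal lemma holds at $\eps=\exp(-n^{1/300})$ and fails at $\eps=e^{-Cn}$. We do not know where the transition lies. More careful bookkeeping would improve the exponent $1/300$, but our proof cannot pass $1/3$, since product mixing for global sets fails beyond that point~\cite{KL}. It would be interesting to decide whether a polynomial bound holds for all $\eps\ge e^{-cn}$.

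\begin{thebibliography}{99}
\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194 (2021), 795--815.
\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.
\bibitem{CLL} E.~Carlen, E.~H. Lieb and M.~Loss. An inequality of Hadamard type for permanents. \emph{Methods Appl. Anal.} 13 (2006), 1--17.
\bibitem{CU} H.~Cohn and C.~Umans. A group-theoretic approach to fast matrix multiplication. In \emph{Proc. 44th FOCS} (2003), 438--449.
\bibitem{DF} I.~Dinur and E.~Friedgut. Intersecting families are essentially contained in juntas. \emph{Combin. Probab. Comput.} 18 (2009), 107--122.
\bibitem{Eberhard} S.~Eberhard. Product mixing in the alternating group. \emph{Discrete Analysis} 2016:2.
\bibitem{EL} D.~Ellis and N.~Lifshitz. Approximation by juntas in the symmetric group, and forbidden intersection problems. \emph{Duke Math. J.} 171 (2022), 1417--1467.
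\bibitem{FKLM} Y.~Filmus, G.~Kindler, N.~Lifshitz and D.~Minzer. Hypercontractivity on the symmetric group. arXiv:2009.05503.
\bibitem{Fox} J.~Fox. A new proof of the graph removal lemma. \emph{Ann. of Math.} 174 (2011), 561--579.
\bibitem{FL} J.~Fox and L.~M. Lov\'asz. A tight bound for Green's arithmetic triangle removal lemma in vector spaces. \emph{Adv. Math.} 321 (2017), 287--297.
\bibitem{FLS} J.~Fox, L.~M. Lov\'asz and L.~Sauermann. A polynomial bound for the arithmetic $k$-cycle removal lemma in vector spaces. \emph{J. Combin. Theory Ser. A} 160 (2018), 186--201.
\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194 (2021), 475--495.
\bibitem{GPW} M.~G\"o\"os, T.~Pitassi and T.~Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.} 49 (2020).
\bibitem{Gowers} W.~T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.} 17 (2008), 363--387.
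\bibitem{Green} B.~Green. A Szemer\'edi-type regularity lemma in abelian groups, with applications. \emph{Geom. Funct. Anal.} 15 (2005), 340--376.
\bibitem{GR} B.~Green and I.~Z. Ruzsa. Sum-free sets in abelian groups. \emph{Israel J. Math.} 147 (2005), 157--188.
\bibitem{Kedlaya} K.~S. Kedlaya. Large product-free subsets of finite groups. \emph{J. Combin. Theory Ser. A} 77 (1997), 339--343.
\bibitem{KL} P.~Keevash and N.~Lifshitz. Sharp hypercontractivity for symmetric groups and its applications. arXiv:2307.15030.
\bibitem{KLM} P.~Keevash, N.~Lifshitz and D.~Minzer. On the largest product-free subsets of the alternating groups. \emph{Invent. Math.} 237 (2024), 1329--1375.
\bibitem{KSV} D.~Kr\'al', O.~Serra and L.~Vena. A combinatorial proof of the removal lemma for groups. \emph{J. Combin. Theory Ser. A} 116 (2009), 971--978.
\bibitem{KZ} A.~Kupavskii and D.~Zakharov. Spread approximations for forbidden intersections problems. \emph{Adv. Math.} 445 (2024), 109653.
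\bibitem{MNSZ} E.~Mossel, J.~Niles-Weed, N.~Sun and I.~Zadik. A second moment proof of the spread lemma. arXiv:2209.11347.
\bibitem{ST} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.} 201 (2015), 925--992.
\end{thebibliography}
\end{document}
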